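# The exceptional set in Goldbach's problem below the square-root barrier

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that all but $O(X^{1/7})$ even integers up to $X$ are sums of two primes, and that the Hardy–Littlewood asymptotic formula fails for at most $O(X^{1/3+\varepsilon})$ of them. The best previous exponent was $1/2$, even under the Generalized Riemann Hypothesis (GRH). The only non-classical input is a zero-free half-plane for Dirichlet $L$-functions. The new ingredient is an elementary inequality that gives Type II information on average over an arbitrary sparse set of integers.

## 1. Introduction

Let $E(X)$ be the number of even $h\le X$ that are not sums of two primes.

### Previous results

The Deuring–Heilbronn phenomenon, given in explicit form by Benli, Goel, Twiss and Zaman [1], has two classical applications. One is Linnik's theorem. The other is the bound $E(X)\ll X^{1-\delta}$ of Montgomery and Vaughan [14]. Finer information on zeros near $s=1$ led to the exponents $0.72$ (Pintz) and $0.7$ (Zhao); see [18].

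In 2026 the obstacle posed by these zeros was removed.

**Theorem Z** (OpenAI [15], with $c_0=1/8$). *There is $c_0>0$ such that no Dirichlet $L$-function vanishes in $\Re s>1-c_0$.*

From the zero-free half-plane, Pintz and Althöfer [16] obtained $E(X)\ll X^{7/12+\varepsilon}$, and Li and Liu [10] reached the exponent $1/2$. This matches the bound
$$E(X)\ll X^{1/2+\varepsilon},$$
which Hardy and Littlewood [6] deduced from GRH in 1924. Goldston [5] replaced $X^\varepsilon$ by a power of $\log X$. A proof of GRH has recently been announced; see the written account [11]. To my knowledge, no exponent below $1/2$ has been obtained, with or without GRH.

### New results

Let $\mathfrak S(h)=\sum_{q\ge1}\mu^2(q)c_q(h)/\varphi(q)^2$ be the singular series, where $c_q$ is the Ramanujan sum. For even $h$ we have $\mathfrak S(h)\ge1$.

**Theorem 1.** *There is $\eta>0$ such that $E(X)\ll X^{1/7-\eta}$. The same bound holds for the number of even $h\le X$ that are not differences of two primes up to $2X$.*

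**Theorem 2.** *For every $\varepsilon>0$ there is $\delta>0$ such that, for all but $O(X^{1/3+\varepsilon})$ integers $1\le h\le X$,*
$$\sum_{n<h}\Lambda(n)\Lambda(h-n)=\mathfrak S(h)h+O(X^{1-\delta}),\qquad \sum_{n\le X}\Lambda(n)\Lambda(n+h)=\mathfrak S(h)X+O(X^{1-\delta}).$$

**Theorem 3.** *For every $\varepsilon>0$, all but $O(X^\varepsilon)$ even $h\le X$ have the form $p_1+p_2p_3$ with $p_1,p_2,p_3$ prime.*

Theorem Z comes from a recent preprint, and I use it as a black box. Any $c_0>0$ suffices. A reader may prefer to treat it as a hypothesis, one much weaker than GRH.

### The idea

The classical argument combines Bessel's inequality with a pointwise bound for $\sum_{n\le X}\Lambda(n)e(n\theta)$ on the minor arcs. Under GRH that bound is $X^{3/4+\varepsilon}$, which gives the exponent $1/2$. We keep the exceptional set $H$ in the argument instead.

Here is the motivation. Suppose a convolution $\alpha*\beta$, with $\beta$ supported near $N$, has a large correlation at every $h\in H$. Then the differences $h-h'$ act as approximate periods of $\alpha*\beta$. If $|H|$ is much larger than $N$, each $n\approx N$ divides many of these differences. Writing $h-h'=mn$, we find that $m$ is an approximate period of $\alpha$. So the whole progression $mn'$, $n'\approx N$, consists of approximate periods of $\alpha*\beta$. This can be ruled out with Dirichlet characters. Lemma 4 carries out the passage from $H$ to a progression rigorously.

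The other tools are familiar. Lemmas 6 and 7 follow the usual treatment of almost all short intervals and progressions; compare [12]. The sieve decomposition follows Harman [7]. The weights are in the spirit of Ford and Maynard [4], combined with Chen's switching [2].

## 2. Notation

Throughout, $X$ is large. We write $A\lessapprox B$ if $|A|\ll_\varepsilon X^\varepsilon B$ for every $\varepsilon>0$. Implied constants may depend on fixed parameters. We use the divisor bound freely.

Put $\widehat f(\theta)=\sum_n f(n)e(n\theta)$ for $\theta\in\mathbb T=\mathbb R/\mathbb Z$. Let $1_{\mathbb P}$ be the indicator of the primes. For an interval $I$, let $s_I$ be the indicator of the positive integers all of whose prime factors lie in $I$, and let $\mu_I=\mu s_I$.

The Fejér kernel $F_L(\theta)=\sum_{|j|<L}(1-|j|/L)e(j\theta)$ satisfies
$$0\le F_L(\theta)\le\min\Big(L,\frac1{L\|\theta\|^2}\Big),\qquad F_L(\theta)\gg L\quad\text{if }\|\theta\|\le\frac1{2L}.$$

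Define
$$\mathfrak M(Q)=\{\theta:\ \|q\theta\|\le Q/X\text{ for some }1\le q\le Q\},\qquad \mathfrak m(Q)=\mathbb T\setminus\mathfrak M(Q).$$
By Dirichlet's theorem, $\mathfrak M(X^{1/2})=\mathbb T$.

Let $1\le K\le X^{1/2}$. A *$K$-test polynomial* is a sum
$$C(\theta)=\frac1{|H|}\sum_{h\in H}\epsilon_he(-h\theta),\qquad H\subset[-X,X]\cap\mathbb Z,\quad |H|\ge K,\quad|\epsilon_h|\le1.$$
Clearly $|C|\le1$. Write $|C(\theta)|^2=\sum_{|k|\le2X}r(k)e(k\theta)$. Since $\sum_k|r(k)|\le1$, we have
$$r(0)\le\frac1K,\qquad \sum_{m\ne0}\sum_{n\ge1}|r(mn)|\lessapprox1. \tag{1}$$

We always take $Q=X^\varpi$ with $0<\varpi\le1/10$ fixed. Define the seminorm
$$\|f\|_{K,Q}=\sup_C\Big(\frac1X\int_{\mathfrak m(Q)}|\widehat f\,C|^2\Big)^{1/2},$$
where $C$ runs over $K$-test polynomials. By Parseval,
$$\|f\|_{K,Q}^2\le X^{-1}\sum_n|f(n)|^2. \tag{2}$$
A function $f$, depending on $X$, is *$K$-negligible* if for every $\varpi$ there is $\delta>0$ with $\|f\|_{K,Q}\lessapprox X^{-\delta}$.

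## 3. The dilation inequality

**Lemma 4.** *Let $M,N$ be positive integers, and let $U(\theta)=\sum_{m\le M}\sum_{n\le N}\alpha_m\beta_ne(mn\theta)$ with $|\alpha_m|,|\beta_n|\le1$. Let $G\in L^2(\mathbb T)$ and put*
$$\mathcal B=\max_{1\le m<2M}\frac1{2N}\int_{\mathbb T}|G(\theta)|^2F_{2N}(m\theta)\,d\theta.$$
*Then for every $K$-test polynomial $C$,*
$$\Big(\int_{\mathbb T}|UGC|\Big)^2\lessapprox MN\Big(\frac NK\|G\|_2^2+\mathcal B\Big).$$

*Proof.* Let $T=\int|UGC|$. Choose $Z$ with $|Z|=|GC|$ and $T=\int UZ$. Cauchy–Schwarz in $m$ gives
$$T^2\le2M\sum_{|m|<2M}\Big(1-\frac{|m|}{2M}\Big)\Big|\sum_{n\le N}\beta_n\int Z(\theta)e(mn\theta)\,d\theta\Big|^2.$$
Expanding the square and summing over $m$,
$$T^2\le2M\sum_{n,n'\le N}\iint|Z(\theta)Z(\theta')|\,F_{2M}(n\theta-n'\theta')\,d\theta\,d\theta'.$$

Now pair the factors crosswise:
$$2|Z(\theta)Z(\theta')|\le|G(\theta)C(\theta')|^2+|G(\theta')C(\theta)|^2.$$
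The kernel is symmetric under $(n,\theta)\leftrightarrow(n',\theta')$, so
$$T^2\le2M\sum_{n,n'\le N}\iint|G(\theta)|^2|C(\theta')|^2F_{2M}(n\theta-n'\theta')\,d\theta\,d\theta'.$$

The double integral is nonnegative for every integer $n$. We may therefore extend the sum over $n$ to $|n|<2N$, with weight $2(1-|n|/2N)$. Expanding $F_{2M}$ again, we obtain
$$T^2\le4M\sum_{|m|<2M}\Big(\int|G(\theta)|^2F_{2N}(m\theta)\,d\theta\Big)\sum_{n'\le N}|r(mn')|.$$
By (1), the term $m=0$ of this sum is at most $2N\|G\|_2^2\cdot N/K$. The remaining terms total $\lessapprox N\mathcal B$. ∎

## 4. Character sums

This is the only section that uses Theorem Z directly. Put $c=\min(c_0/2,1/4)$. For $\chi$ modulo $q\le X^2$, $|t|\le2X^2$ and $1\le x\le2X$,
$$\sum_{n\le x}\Lambda(n)\chi(n)n^{-it}=1_{\chi=\chi_0}\frac{x^{1-it}}{1-it}+O(x^{1-c}\log^2X). \tag{3}$$
To see this, apply Perron's formula at height $X^3$ and move the contour to $\Re s=1-c$. Every zero is at distance at least $c$ from the contour, so the partial fraction expansion gives $L'/L\ll\log X$ on it.

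**Lemma 5.** *For each $\omega\in(0,1)$ there is $b=b(\omega)\in(0,1/8)$ with the following property. Let $\chi$ have modulus at most $X^2$ and let $|t|\le X^2$. Suppose that $\chi$ is nonprincipal or $|t|\ge X^\omega$. Then*
$$\sum_{n\le x}g(n)\chi(n)n^{-it}\lessapprox x^{1-b}\qquad(1\le x\le X)$$
*for $g\in\{1,\log,1_{\mathbb P},s_I,\mu_I\}$, uniformly in the interval $I$.*

*Proof.* Let $c_1=\min(c,\omega)$ and $b=c_1/8$. For $|t'-t|\le X^\omega/2$ and $x\le X$, (3) gives
$$\sum_{p\le x}\chi(p)p^{-it'}\log p\ll x^{1-c_1}\log^2X.$$
The case $g=1_{\mathbb P}$ follows by partial summation.

Next let $1-b\le\sigma\le2$, and consider $\sum_{p\in I,\,p\le X}\chi(p)p^{-\sigma-it'}$. The primes up to $(\log X)^{4/c_1}$ trivially contribute $O(\sqrt{\log X})$. The others contribute $O(1)$, by partial summation. Hence
$$\prod_{p\in I,\ p\le X}\big(1-\chi(p)p^{-s-it}\big)^{\pm1}\lessapprox1\qquad(1-b\le\Re s\le2,\ |\Im s|\le X^\omega/2).$$
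Perron's formula at height $x^b$, with the contour moved to $\Re s=1-b$, now gives the cases $\mu_I$ and $s_I$. Finally, $1=s_{[2,\infty)}$, and the case $\log$ follows by partial summation. ∎

**Lemma 6.** *Let $a_n\lessapprox1$ be supported on $[Y,4Y]$, where $1\le Y\le X$. Let $0\le B_0<B_1\le1$, and let $R$ be a fixed positive power of $X$. Then*
$$\int_{B_0\le|\xi|\le B_1}\Big|\sum_na_ne(n\xi)\Big|^2d\xi\ll\frac1Y\int_{\mathcal T}\Big|\sum_na_nn^{-it}\Big|^2dt+\frac1X,$$
*where $\mathcal T=\{t:\ B_0Y-R\le|t|\le100B_1Y+R\}$.*

*Proof.* Fix a smooth function $v$ supported on $[1/2,5]$ and equal to $1$ on $[1,4]$. Let $k$ be supported on $B_0\le|\xi|\le B_1$, with $\|k\|_2=1$. Put
$$P(x)=v(x/Y)\int k(\xi)e(x\xi)\,d\xi,\qquad \widetilde P(t)=\int_0^\infty P(x)x^{it}\frac{dx}x.$$
By Mellin inversion,
$$\int k(\xi)\sum_na_ne(n\xi)\,d\xi=\frac1{2\pi}\int\widetilde P(t)\sum_na_nn^{-it}\,dt.$$
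By Plancherel, $\int|\widetilde P|^2\ll1/Y$.

For $t\notin\mathcal T$, the phase $2\pi\xi Yx+t\log x$ has derivative $\gg|t|+R$ in absolute value on $[1/2,5]$. Its higher derivatives are $O(|t|)$. Repeated integration by parts gives $\widetilde P(t)\ll_j(|t|+R)^{-j}$ for every $j$. Now apply Cauchy–Schwarz on $\mathcal T$ and take the supremum over $k$. ∎

## 5. Type II and Type I estimates

Call $\beta$ *standard* if it is the restriction to an interval of one of $1$, $\log$, $1_{\mathbb P}$, $\mu_I$.

**Lemma 7.** *Fix $\eta>0$ and $\varpi$. Put $b=b(\varpi/4)$ and $R=X^{\min(b\eta/2,\,\varpi/10)}$. Let $u=\alpha*\beta$, where $\alpha\lessapprox1$ is supported on $(M,2M]$, and $\beta$ is standard and supported on $(N,2N]$. Suppose $X^\eta/2\le N\le X^{1/2}$ and $X/R\le MN\le X$. Then for $1\le m\le6M$,*
$$\int_{\theta\in\mathfrak m(Q),\ \|m\theta\|\le R/N}|\widehat u(\theta)|^2\,d\theta\lessapprox\frac XR.$$

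*Proof.* Each $\theta$ in the range has the form $a/q+\xi$ with $q\mid m$, $(a,q)=1$ and $|\xi|\le R/(mN)$. If $q\le Q^{1/2}$, then $\theta\in\mathfrak m(Q)$ also forces $|\xi|\ge Q^{1/2}/X$. Let $\Xi_q$ be the set of $\xi$ satisfying these conditions. There are $\lessapprox1$ choices of $q$, so we fix one.

The sets $a/q+\Xi_q$ are disjoint, and $\lessapprox X/R$ integers $n\le4X$ have $(n,q)>R$. By Parseval we may discard these $n$. We split the others according to $d=(n,q)\le R$, fix $d$, and put $q'=q/d$. It remains to bound
$$\mathcal I=\sum_{\substack{a\bmod q\\(a,q)=1}}\int_{\Xi_q}\Big|\sum_{(n,q')=1}u(dn)e\Big(\frac{an}{q'}+dn\xi\Big)\Big|^2d\xi.$$

Each class modulo $q'$ has $d$ lifts modulo $q$. Expand $e(an/q')$ in Dirichlet characters and use orthogonality in $a$. Then apply Lemma 6 in the variable $d\xi$, with $Y=MN/d$. This gives
$$\mathcal I\ll1+\frac R{MN}\sum_{\chi\bmod q'}\frac{|\tau(\chi)|^2}{\varphi(q')}\int_{\mathcal T}\Big|\sum_nu(dn)\chi(n)n^{-it}\Big|^2dt. \tag{4}$$
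The Gauss sums satisfy $|\tau(\chi)|^2\le q'$ and $|\tau(\chi_0)|\le1$. On $\mathcal T$ we have $|t|\le T$, where $T\asymp RM/m$. If $q\le Q^{1/2}$, we also have $|t|\ge Q^{1/2}/R-R\ge Q^{1/4}$ on $\mathcal T$.

The Dirichlet polynomial in (4) equals $\sum_{d_1d_2=d}A(\chi,t)B(\chi,t)$, where
$$A=\sum_{(l,d_2)=1}\alpha(d_1l)\chi(l)l^{-it},\qquad B=\sum_n\beta(d_2n)\chi(n)n^{-it}.$$
If $\chi\ne\chi_0$ or $|t|\ge Q^{1/4}$, Lemma 5 gives $B\lessapprox N^{1-b}$. The factor $d_2$ causes no difficulty:

- We have $\mu_I(d_2n)=\mu_I(d_2)\mu_I(n)1_{(n,d_2)=1}$, and the coprimality condition is absorbed by inducing $\chi$ to the modulus $q'd_2$.
- We have $\log(d_2n)=\log d_2+\log n$.
- For $1_{\mathbb P}$ and $d_2>1$, the sum has at most one term.

In the remaining case $\chi=\chi_0$ and $q>Q^{1/2}$. Then $q'\ge Q^{1/2}/R$, and we use $B\lessapprox N$. So in all cases
$$\frac{|\tau(\chi)|^2}{\varphi(q')}|B|^2\lessapprox N^2\big(N^{-2b}+RQ^{-1/2}\big)\qquad(t\in\mathcal T).$$

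The mean value theorem for Dirichlet polynomials [13, Theorem 6.4] gives
$$\sum_{\chi\bmod q'}\int_{-T}^T|A|^2dt\lessapprox(q'T+M)M\ll RM^2.$$
Therefore $\mathcal I\lessapprox1+R^2X(N^{-2b}+RQ^{-1/2})\ll X/R$. ∎

**Proposition 8 (Type II).** *For each $\eta>0$ and $\varpi$ there is $\delta=\delta(\eta,\varpi)>0$ with the following property. Let $\alpha\lessapprox1$ be arbitrary, let $\beta$ be standard and supported on $[X^\eta,KX^{-\eta}]$, and let $J\subset[1,X]$ be an interval. Then, uniformly,*
$$\|(\alpha*\beta)1_J\|_{K,Q}\lessapprox X^{-\delta}.$$

*Proof.* Take $R$ as in Lemma 7. First let $u=\alpha*\beta$, where $\alpha$ is supported on $(M,2M]$ and $\beta$ on $(N,2N]$, with $MN\le X$ and $X^\eta/2\le N\le KX^{-\eta}$. We claim that
$$\|u\|_{K,Q}\lessapprox R^{-1/4}. \tag{5}$$

If $MN<X/R$, this follows from (2). Otherwise apply Lemma 4 with lengths $\lceil2M\rceil$ and $\lceil2N\rceil$, taking $U=\widehat u$ and $G=\widehat u\,1_{\mathfrak m(Q)}$. We have $\|G\|_2^2\lessapprox X$. For $L=2\lceil 2N\rceil$, the function $F_L(m\theta)/L$ is at most $1$, and it is at most $R^{-2}$ when $\|m\theta\|>R/N$. So Lemma 7 gives $\mathcal B\lessapprox X/R$. Hence
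$$\Big(\int_{\mathfrak m(Q)}|\widehat u|^2|C|\Big)^2\lessapprox X^2(X^{-\eta}+R^{-1})\ll X^2/R.$$
Since $|C|^2\le|C|$, this proves (5).

In general, put $\Delta=R^{-1/6}$. Split the range of the variable $n$ of $\beta$ into $\lessapprox1/\Delta$ intervals, each contained in some $(N,(1+\Delta)N]$. On each, replace the condition $mn\in J$ by $mN\in J$, and split $m$ dyadically. The total change in the function is $\lessapprox1$ pointwise, and is supported within $\Delta X$ of the endpoints of $J$. By (5) and (2),
$$\|(\alpha*\beta)1_J\|_{K,Q}\lessapprox\Delta^{-1}R^{-1/4}+\Delta^{1/2}\ll R^{-1/12}.\qquad∎$$

**Proposition 9 (Type I).** *Let $\alpha\lessapprox1$ be supported on $[1,D]$, with $D\le X$. Let $\beta$ be $1$ or $\log$ restricted to an interval, and let $J\subset[1,X]$ be an interval. Then $u=(\alpha*\beta)1_J$ satisfies*
$$\|u\|_{K,Q}^2\lessapprox\frac{D^2}{XK}+\frac1K+\frac1Q.$$

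*Proof.* Cover $\mathfrak m(Q)$ by $O(\log X)$ sets $\mathfrak m(P)\cap\mathfrak M(2P)$ with $Q\le P\le X^{1/2}$. By Dirichlet's theorem, each $\theta\in\mathfrak m(P)$ satisfies $|\theta-a/q|\le q^{-2}$ for some reduced fraction with $P<q\le X/P$. So [17, Lemma 2.2] gives
$$\widehat u(\theta)\lessapprox\sum_{d\le D}\min\big(X/d,\|d\theta\|^{-1}\big)\lessapprox D+X/P.$$
With $L=\lfloor X/4P\rfloor$, (1) gives
$$\int_{\mathfrak M(2P)}|C|^2\ll\frac1L\sum_{q\le2P}\int_{\mathbb T}|C(\theta)|^2F_L(q\theta)\,d\theta\lessapprox\frac PX\Big(\frac PK+1\Big).$$
Also $\int_{\mathbb T}|C|^2\le1/K$. Hence the integral of $|\widehat uC|^2$ over each covering set is $\lessapprox D^2/K+X/K+X/P$. ∎

## 6. From the seminorm to correlations

Call $f$ *equidistributed* if there is $b>0$ such that, for all $q\le X^b$, all $x\le X$ and all nonprincipal $\chi\bmod q$,
$$\sum_{n\le x}f(n)\chi(n)\lessapprox X^{1-b},\qquad\sum_{(n,q)>1}|f(n)|\lessapprox X^{1-b}.$$

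**Proposition 10.** *Let $f\lessapprox1$ be supported on $[1,X]$, equidistributed and $K$-negligible. Then there is $\delta>0$ such that, for all but at most $2K$ integers $1\le h\le X$,*
$$\sum_{n<h}f(n)\Lambda(h-n)=\mathfrak S(h)\sum_{n<h}f(n)+O(X^{1-\delta}),$$
$$\sum_nf(n)\Lambda(h+n)=\mathfrak S(h)\sum_nf(n)+O(X^{1-\delta}).$$

*Proof.* We may assume $b\le c$. Take $Q=X^{b/5}$, and put
$$S(\theta)=\sum_{n\le X}\Lambda(n)e(n\theta),\qquad V(\theta)=\sum_{n\le X}e(n\theta).$$
The first correlation equals $\int_{\mathbb T}\widehat f(\theta)S(\theta)e(-h\theta)\,d\theta$.

*Major arcs.* The set $\mathfrak M(Q)$ is the disjoint union of the arcs $a/q+\xi$ with $q\le Q$, $(a,q)=1$ and $|\xi|\le Q/(qX)$. Its measure is $O(Q^2/X)$. Expansion in characters, partial summation and (3) give, on these arcs,
$$\widehat f\Big(\frac aq+\xi\Big)-\frac{\mu(q)}{\varphi(q)}\widehat f(\xi)\lessapprox Q^2X^{1-b},\qquad S\Big(\frac aq+\xi\Big)-\frac{\mu(q)}{\varphi(q)}V(\xi)\lessapprox Q^2X^{1-b}.$$
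So, up to an error $\lessapprox Q^4X^{1-b}=X/Q$, the major arcs contribute
$$\sum_{q\le Q}\frac{\mu^2(q)c_q(h)}{\varphi(q)^2}\int_{|\xi|\le Q/(qX)}\widehat f(\xi)V(\xi)e(-h\xi)\,d\xi.$$
By Cauchy–Schwarz and $|V(\xi)|\le\|\xi\|^{-1}$, extending the integral to $\mathbb T$ changes it by $\lessapprox X(q/Q)^{1/2}$. The full integral is $\sum_{n<h}f(n)$. Since $|c_q(h)|\le(q,h)$, these errors total $\lessapprox XQ^{-1/2}$, and the tail $q>Q$ of $\mathfrak S(h)$ is $\lessapprox1/Q$. This gives the main term, with a power saving, for every $h$.

*Minor arcs.* Choose $\delta>0$ so that $\|f\|_{K,Q}\lessapprox X^{-2\delta}$. Let $H$ be the set of $h$ for which the integral over $\mathfrak m(Q)$ exceeds $X^{1-\delta}$ in absolute value. If $|H|\ge K$, a suitable choice of phases $\epsilon_h$ gives a $K$-test polynomial with
$$X^{1-\delta}\le\int_{\mathfrak m(Q)}|\widehat fSC|\le X^{1/2}\|f\|_{K,Q}\|S\|_2\lessapprox X^{1-2\delta}.$$
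This is impossible for large $X$, so $|H|<K$.

For the second correlation, use $S(\theta)=\sum_{n\le2X}\Lambda(n)e(-n\theta)$ and $V(\theta)=\sum_{n\le2X}e(-n\theta)$, and replace $h$ by $-h$. ∎

## 7. Proofs of Theorems 2 and 3

**Proof of Theorem 2.** Let $0<\eta<1/100$ and $K=X^{1/3+\eta}$. By (3), $\Lambda1_{[1,X]}$ is equidistributed, and $\sum_{n\le x}\Lambda(n)=x+O(X^{1-c}\log^2X)$ for $x\le X$. By Proposition 10, it suffices to show that $\Lambda1_{[1,X]}$ is $K$-negligible.

On $[1,X]$, Heath-Brown's identity [8] gives
$$\Lambda=\sum_{j=1}^3(-1)^{j-1}\binom3j\,(\mu1_{[1,X^{1/3}]})^{*j}*1^{*(j-1)}*\log.$$
Split each of the at most six variables into the ranges
$$[1,X^\eta),\qquad[X^\eta,X^{1/3}],\qquad(X^{1/3},X^{1/2}],\qquad(X^{1/2},X].$$
If some variable lies in the second range, Proposition 8 applies.

Otherwise, all the Möbius variables lie in the first range. At most two variables exceed $X^{1/3}$, and at most one exceeds $X^{1/2}$. Among the variables weighted by $1$ or $\log$, choose one in the highest range. The product of all the others is at most $D=X^{1/2+5\eta}$. Proposition 9 applies, since $D^2/(XK)\le X^{-1/5}$. ∎

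**Proof of Theorem 3.** Let $\eta>0$ be small, and put $K=X^{3\eta}$ and $Y=X^{1-\eta}/8$. Take
$$f=(1_{\mathbb P}1_{(X^\eta,2X^\eta]})*(1_{\mathbb P}1_{(Y,2Y]}).$$
This function is supported on $[1,X/2]$ and has sum $\gg X/\log^2X$. It is equidistributed by Lemma 5 and $K$-negligible by Proposition 8. Apply Proposition 10 to even $h\in(X/2,X]$. Proper prime powers $h-n$ contribute $\lessapprox X^{1/2}$. Summing over dyadic ranges gives $O(X^{3\eta})$ exceptions. ∎

## 8. Proof of Theorem 1

Let $0<\eta<1/200$, and put
$$K=X^{1/7-\eta},\qquad z=X^{1/7-2\eta},\qquad D=X^{4/7-2\eta},\qquad J=(X/4,X/2].$$
Define
$$\lambda=\mu_{[z,\infty)}\cdot\big(1_{[1,X^{3/7}]}+1_{(X^{1/2},D]}\big),\qquad \rho=(\lambda*s_{[z,\infty)})1_J.$$
Thus $\rho$ is bounded, equals $1$ on the primes of $J$, and vanishes on integers with a prime factor below $z$.

### 8.1. Proposition 10 applies to $\rho$

For nonprincipal $\chi$ of modulus less than $z$, Lemma 5 gives
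$$\sum_{n\le x}\rho(n)\chi(n)\lessapprox\sum_{d\le D}(X/d)^{1-b}\ll X(D/X)^b.$$
So $\rho$ is equidistributed.

To show that $\rho$ is $K$-negligible, fix $\varpi$. Let $\delta_1=\delta(\eta/2,\varpi)$ be as in Proposition 8. Put $\eta_1=\min(\eta,\delta_1)/2$ and $y=X^{\eta_1}$. Then
$$\rho=(\rho_0*\mu_{[y,z)})1_J,\qquad\text{where }\rho_0=\lambda*1*\mu_{[2,y)}.$$

*Primes in $[y,z)$.* Let $\gamma(m)=-\mu_{[y,z)}(m)/(1+\omega(m))$, where $\omega(m)$ counts distinct prime factors. As in Ramaré's identity,
$$\mu_{[y,z)}=1_{\{1\}}+\gamma*(1_{\mathbb P}1_{[y,z)})+\mathcal E,$$
where $\mathcal E\lessapprox1$ is supported on integers divisible by $p^2$ for some $p\ge y$. By (2), the contribution of $\mathcal E$ to $\rho$ has seminorm $\lessapprox y^{-1/2}$. Proposition 8, with parameter $\eta_1$, saves a power of $X$ on the middle term. It remains to treat $\rho_01_J$.

*Primes below $y$.* Let $n>X^\eta$ be squarefree with all prime factors below $y$. Multiply these primes in increasing order, and let $p$ be the one at which the product first exceeds $X^\eta$. Sorting by $p$ gives the identity
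$$\mu_{[2,y)}=\mu_{[2,y)}1_{[1,X^\eta]}-\sum_{p<y}1_{\{p\}}*\mu_{(p,y)}*\big(\mu_{[2,p)}1_{(X^\eta/p,\,X^\eta]}\big).$$
The first term contributes to $\rho_01_J$ a Type I sum of level $DX^\eta$. Proposition 9 saves a power of $X$ on it, since $(DX^\eta)^2/(XK)=X^{-\eta}$.

In each of the other terms, the last factor is standard and supported on $[X^{\eta/2},X^\eta]$. By Proposition 8, their total contribution has seminorm $\lessapprox yX^{-\delta_1}\le X^{-\delta_1/2}$. Hence $\rho$ is $K$-negligible.

### 8.2. Reduction to an integral

Non-squarefree integers in the support of $\rho$ number $O(X/z)$ and may be ignored. For squarefree $n=p_1\cdots p_k\in J$ with all $p_i\ge z$, put $x_i=7\log p_i/\log X$. Then $k\le7$, $x_i\ge1-14\eta$, and $\sum x_i=7+o(1)$. Writing $x_S=\sum_{i\in S}x_i$, we have
$$\rho(n)=W(x):=\sum_{S\subset\{1,\dots,k\}}(-1)^{|S|}\Phi(x_S),\qquad\Phi=1_{[0,3]}+1_{(7/2,\,4-14\eta]}.$$

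On the simplex $\{x_i\ge1-14\eta,\ \sum x_i=7\}$ consider the measure
$$d\nu_k=\frac7{k!}\,\frac{dx_1\cdots dx_{k-1}}{x_1\cdots x_k}.$$
The function $W$ is locally constant off finitely many hyperplanes, and these meet the simplex in sets of measure zero. So the prime number theorem gives
$$\sum_n\rho(n)=\Big(1+\sum_{k=2}^7\int W\,d\nu_k+o(1)\Big)\frac X{4\log X}. \tag{6}$$

We also use the classical upper bound from the switching step of Chen's theorem. Let $\mathcal A$ be the multiset of products $p_1\cdots p_k\in J$ with $p_i\in I_i$, where $k\ge2$ and the $I_i\subset[z,X]$ are intervals. Uniformly for even $h\in(X/2,X]$,
$$\sum_{n\in\mathcal A}\Lambda(h\pm n)\le(4+o(1))\,\mathfrak S(h)|\mathcal A|+O(X/\log^2X). \tag{7}$$
Indeed, $\mathcal A$ has level of distribution $D_0=X^{1/2-o(1)}$ by the Bombieri–Vinogradov theorem for convolutions [9, Theorem 17.4]. The linear sieve [3, Chapter 12] then bounds the number of prime values $h\pm n$ by $(2+o(1))\mathfrak S(h)|\mathcal A|/\log D_0+O(X/\log^3X)$.

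Write $W^+=\max(W,0)$, and similarly $\rho^+$. Covering the simplices by small boxes and applying (7), we get
$$\sum_{n\text{ composite}}\rho^+(n)\Lambda(h\pm n)\le\Big(4\sum_{k=2}^7\int W^+d\nu_k+o(1)\Big)\frac{\mathfrak S(h)X}{4\log X}. \tag{8}$$

On $J$ we have $1_{\mathbb P}\ge\rho-\rho^+1_{\text{composite}}$. Combine this with Proposition 10, (6) and (8). For all but $2K$ even $h\in(X/2,X]$, we obtain
$$\sum_{p\in J}\Lambda(h\pm p)\ge(\mathcal L(\eta)-o(1))\frac{\mathfrak S(h)X}{4\log X},\qquad \mathcal L(\eta)=1-\sum_{k=2}^7\int(4W^+-W)\,d\nu_k. \tag{9}$$
By dominated convergence, $\mathcal L(\eta)\to\mathcal L(0)$ as $\eta\to0$. We now show that $\mathcal L(0)>0$.

### 8.3. The integral

Set $\eta=0$ and ignore sets of measure zero. The term $k=7$ vanishes. We have $\Phi(s)+\Phi(7-s)=1$ on $[0,7]$. Put
$$\Psi(s)=\Phi(s)-\Phi(7-s)=\begin{cases}+1,&s\in[0,3)\cup(7/2,4),\\-1,&s\in(3,7/2)\cup(4,7].\end{cases}$$
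Pair each set $S$ with its complement. This shows that $W=0$ for even $k$, and that $W=\sum_{|S|\text{ even}}\Psi(x_S)$ for odd $k$.

**Three primes.** Here $W=1-\sum_i\Psi(x_i)$. The two smaller coordinates are below $3$. So $W=-2$ if the largest coordinate is below $3$ or lies in $(7/2,4)$, and $W=0$ otherwise.

The first region is the triangle $x_i=3-2t_i$ with $t_i\ge0$ and $\sum t_i=1$. It has area $2$. On it,
$$\Pi:=x_1x_2x_3=9+12(t_1t_2+t_1t_3+t_2t_3)-8t_1t_2t_3\in[9,13].$$
The uniform means of $t_1t_2$ and $t_1t_2t_3$ are $1/12$ and $1/60$, so $\Pi$ has mean $178/15$. On $[9,13]$ we have $1/\Pi\le(22-\Pi)/117$. The region therefore has $\nu_3$-measure at most
$$\frac76\cdot2\cdot\frac{152}{1755}<0.2021.$$

For the second region, integrate out the two smaller coordinates. By concavity of the logarithm, its $\nu_3$-measure is
$$\int_{7/2}^4\frac{7\log(6-x)}{x(7-x)}\,dx\le\frac7{12}\cdot\frac12\log\frac94<0.2366.$$
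Hence $\int(4W^+-W)\,d\nu_3<2(0.2021+0.2366)<0.878$.

**Five primes.** Every $x_i$ is below $3$, and every sum of two coordinates is below $4$. Thus $W=6-2j$, where $j$ is the number of pairs whose sum lies in $(3,7/2)$.

No two such pairs are disjoint, because the fifth coordinate would then be below $1$. So $j\le4$. For $j=0,1,2,3,4$, the values of $4W^+-W$ are $18,12,6,0,2$. In each case
$$4W^+-W\le18-4j.$$

The simplex has volume $2^4/4!=2/3$, and $x_1\cdots x_5\ge3$ on it. Under the uniform distribution, $t=(x_1+x_2-2)/2$ has density $12t(1-t)^2$. So the uniform mean of $j$ is
$$10\int_{1/2}^{3/4}12t(1-t)^2\,dt=\frac{670}{256}.$$
It follows that
$$\int(4W^+-W)\,d\nu_5\le\frac7{120}\cdot\frac13\cdot\frac23\Big(18-\frac{670}{64}\Big)<0.098.$$

**Conclusion.** We have $\mathcal L(0)>1-0.878-0.098=0.024$. Fix $\eta>0$ so small that $\mathcal L(\eta)>0.02$. Proper prime powers contribute $\lessapprox X^{1/2}$ to the sum in (9). So, for all but $2X^{1/7-\eta}$ even $h\in(X/2,X]$ and for each choice of sign, there are $\gg\mathfrak S(h)X/\log^2X$ primes $p\in J$ with $h\pm p$ prime. Summing over dyadic ranges proves Theorem 1. ∎
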